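\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Nm}{\mathrm N}
\newcommand{\gs}{\mathfrak S}
\newcommand{\gB}{\mathfrak B}
\newcommand{\gE}{\mathfrak E}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gf}{\mathfrak f}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gw}{\mathfrak w}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\bR}{\mathbf R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Prime pairs in number fields]{Correlations of Divisor Sums and Prime Pairs in Number Fields of Unit Rank at Least Four}
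\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a number field of unit rank $r\ge4$ that is not a CM field, we show that the Hardy--Littlewood formula for any admissible pair of linear forms holds with relative error at most $7(3/5)^r+o(1)$. In particular, every totally real field of degree at least five has infinitely many twin primes and infinitely many Sophie Germain primes.
\end{abstract}

\maketitle

\section{Introduction}

Goldston and Y{\i}ld{\i}r{\i}m \cite{GY} evaluated the $k$-correlations of a short divisor sum that approximates the von Mangoldt function. Behind their work stands the same problem for the primes themselves, of which the first case is the prime pair conjecture. In this paper we use the case $k=8$ of such correlations to prove the qualitative prime pair conjecture, with the correct order of magnitude, in number fields that have four independent units and are not CM.

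Let $K$ be a number field of degree $n$, with ring of integers $\OO$ and unit rank $r$. Let $\kappa$ be the residue of $\zeta_K$ at $1$, and put $K_\infty=K\otimes\mathbb R$. An element of $\OO$ is \emph{prime} if it generates a nonzero prime ideal. We consider two forms $a_1\alpha+b_1$ and $a_2\alpha+b_2$ with coefficients in $\OO$, where
\[ a_1a_2\ne0,\qquad h=a_1b_2-a_2b_1\neq0. \]
Their singular series is
\begin{equation} \gs=\prod_{\gp}\Big(1-\frac1{\Nm\gp}\Big)^{-2}\Big(1-\frac{\nu_\gp}{\Nm\gp}\Big), \end{equation}
where $\nu_\gp$ counts the roots of their product modulo $\gp$. The pair is \emph{admissible} if $\gs>0$. Fix a connected component $\mathcal C$ of $K_\infty^\times$, and let
\[ \mathcal R(X)=\{\alpha\in\OO\cap\mathcal C:\ |\Nm\alpha|\le X,\ \text{every conjugate of $\alpha$ has modulus}\ge1\}. \]
This set has order $X(\log X)^r$ elements. Let $\pi_2(X)$ be the number of them at which both forms are prime. The Hardy--Littlewood conjecture, carried over to number fields by Gross and Smith \cite{GS}, predicts that $\pi_2(X)\sim\gs|\mathcal R(X)|(\kappa\log X)^{-2}$.

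\begin{theorem}\label{T1}
Suppose that $K$ is not a CM field and that $r\ge4$. For every admissible pair of forms,
\begin{equation}\label{1.2}
\limsup_{X\to\infty}\left|\frac{(\kappa\log X)^2\,\pi_2(X)}{\gs\,|\mathcal R(X)|}-1\right|\le 7\Big(\frac35\Big)^r .
\end{equation}
Since $7(3/5)^4=0.9072$, it follows that $\pi_2(X)\asymp X(\log X)^{r-2}$.
\end{theorem}

The hypothesis holds for all totally real fields of degree at least $5$ and for all non-CM fields of degree at least $9$. The error in \eqref{1.2} is below one percent when $r\ge13$. The parity phenomenon prevents a sieve alone from placing the ratio in \eqref{1.2} above $0$ or below $2$, and the theorem does both.

\begin{corollary}\label{C1}
Let $K$ be as in Theorem \ref{T1}. There are infinitely many primes $\alpha$ with $\alpha+2$ prime, and infinitely many with $2\alpha+1$ prime. Every nonzero integer of $K$ that is divisible by all prime ideals of norm $2$ is a difference of two primes in infinitely many ways. In each case the absolute norms of both primes may be taken to be rational primes.
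\end{corollary}

Many CM fields, including $\mathbb Q(\zeta_p)$ for primes $p\ge11$, inherit twin primes from their maximal real subfield $K^+$.

\begin{corollary}\label{C2}
Let $K$ be a CM field with $r\ge4$. Suppose that $K/K^+$ is unramified at all finite primes, or is ramified at a prime of odd norm at least $5$. Then $K$ has infinitely many twin primes.
\end{corollary}

Over $\mathbb Z$, short divisor sums have led to small gaps between primes \cite{GPY} and then to bounded gaps \cite{Zh,Ma}; see \cite{St} for recent work. Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{CHLPT} extended bounded gaps to all number fields. These results find two primes among many forms, without saying which two. Kai \cite{Kai} has asymptotic formulas over number fields for systems of finite complexity, a class that excludes prime pairs. Sawin and Shusterman \cite{SS} proved the twin prime asymptotic in $\mathbb F_q[T]$ for suitable $q$, using features of positive characteristic. We know of no published proof of the twin prime conjecture in the ring of integers of a number field. Our method says nothing about $\mathbb Z$, it does not give an exact asymptotic formula in any fixed field, and it is ineffective.

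The starting point is that a prime pair with difference $h$ gives one with difference $hu$ for every unit $u$. In Section 2 we use this to turn the problem into a ternary one, whose third variable takes only about $(\log X)^r$ values. In Section 3 we show that the normalized exponential sum over the units exceeds $(3/5)^r+\epsilon$ only on a set of measure $O(X^{-3/5-\delta})$. In Section 4 we show that on such a set the primes behave as expected. On the remaining frequencies Parseval's identity loses a factor $\log X$, and Sections 5 and 6 replace this factor by $8-1=7$. Here $8$ is the order of the correlation that we need, which limits the length of the divisor sum to $X^{1/8}$. The last section combines these estimates.

\emph{Notation.} We put $L=\log X$, and $X$ is always large in terms of every fixed parameter. The letters $c$ and $C$ denote small and large positive constants that may change from line to line. All constants may depend on $K$, the forms, and the smooth weight $w$ below. The bracket $[P]$ is $1$ if $P$ is true and $0$ otherwise. The infinite places are $v=0,\dots,r$, with local degrees $n_v$, and we write $|x|_v=|x_v|^{n_v}$ and $\|x\|=\max|x_v|$. We put $e(x)=\exp(2\pi i\operatorname{Tr}x)$. The dual group $\TT$ of $\OO$ is $K_\infty$ modulo the inverse different, with Haar probability measure, and $\gq^\perp\subset\TT$ is the annihilator of the ideal $\gq$. For functions on $\OO$ we write
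\[ \ip fg=\frac1X\sum_xf(x)\overline{g(x)},\qquad \|f\|_p^p=\frac1X\sum_x|f(x)|^p. \]

\section*{Acknowledgment of methods}

Treating two primes and a very thin set by a large deviation estimate goes back to Linnik's work on powers of $2$; see Gallagher \cite{Ga2}. Lemma \ref{L22} is Romanoff's argument \cite{Ro}, and Lemma \ref{L32} is an analogue of Bonami's inequality. We use the measure rigidity theorem of Einsiedler and Lindenstrauss \cite{EL}, which extends Rudolph's theorem. Lemma \ref{L43} follows the proof of Montgomery's density theorem \cite{Mo}. The use of a sieve majorant to remove a logarithm from Parseval's identity comes from the restriction theory of the primes, as in Green and Tao \cite{GT}. The trace estimates of Section 5 are in the spirit of Helfgott and Radziwi{\l\l} \cite{HR}.

\section{Averaging over the units}

Let $\vartheta(x)=\kappa\log|\Nm x|$ if $x$ is prime, and $\vartheta(x)=0$ otherwise. Put
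\[ \vartheta_1(x)=[x\equiv a_2b_1\ (a_1a_2)]\,\vartheta(x/a_2),\qquad
\vartheta_2(x)=[x\equiv a_1b_2\ (a_1a_2)]\,\vartheta(x/a_1). \]
If $x=a_2(a_1\alpha+b_1)$, then $\vartheta_1(x)\vartheta_2(x+h)=\vartheta(a_1\alpha+b_1)\vartheta(a_2\alpha+b_2)$. Let $\cZ=\{2^{2^i}:i\ge0\}$. For a large fixed $y\in\cZ$ we model $\vartheta$ by
\[ J(x)=\prod_{\Nm\gp\le y}[\gp\nmid x]\Big(1-\frac1{\Nm\gp}\Big)^{-1}. \]
We form $J_1,J_2$ from $J$ as we formed $\vartheta_1,\vartheta_2$ from $\vartheta$. They are periodic modulo $\gw=a_1a_2\prod_{\Nm\gp\le y}\gp$. When $y$ is replaced by a larger number $y'$ we write $J'$ and $J_i'$.

Let $\Gamma$ be a torsion-free subgroup of finite index in $\OO^\times$ whose elements are $1$ modulo $a_1a_2$ and positive at the real places. The functions $\vartheta_i$ and $J_i$ are $\Gamma$-invariant. Fix a basis of $\Gamma$, let $\Gamma(\ell)$ be the set of units whose exponents lie in $[0,\ell)$, and put
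\[ U_\ell(\theta)=\EE_{u\in\Gamma(\ell)}e(u\theta),\qquad H=\lfloor L^{3/4}\rfloor, \]
\[ \cU=\{u\in\Gamma:\ \log|u|_v\le n_vL/n-L^{9/10}\text{ for all }v\}. \]
For a function $\Psi$ on $\TT$, let $\Psi[u]$ be the Fourier multiplier that sends $e(\theta x)$ to $\Psi(hu\theta)e(\theta x)$. We define
\[ A_u=U_H[u],\qquad A=\EE_{u\in\cU}A_u. \]
Thus $Af(x)=\EE f(x+h\mathbf u)$, where $\mathbf u$ is the product of independent random elements of $\cU$ and $\Gamma(H)$. These shifts, and all those in Sections 5 and 6, have size at most $X^{1/n}\exp(-cL^{9/10})$.

Let $w\ge0$ be smooth with compact support in $K_\infty^\times$. Put $w_X(x)=w(x/X^{1/n})$ and $f_i=\vartheta_iw_X$. Giving $\OO$ covolume $1$, let
\[ \mathcal M=\gs\,|\Nm(a_1a_2)|^{-1}\int w^2 . \]
We will prove the following smoothed form of Theorem \ref{T1}.

\begin{theorem}\label{T2}
Under the hypotheses of Theorem \ref{T1},
\[ \limsup_{X\to\infty}|\ip{f_1}{Af_2}-\mathcal M|\le7(3/5)^r\mathcal M. \]
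\end{theorem}

\begin{proof}[Deduction of Theorem \ref{T1}]
Let $w_0\ge0$ be smooth with compact support in $(0,\infty)$. By the unit theorem we may choose $w$ so that $\sum_{u\in\Gamma}w(ux)^2$ is $w_0(|\Nm x|)^2$ on $a_1a_2\mathcal C$ and zero elsewhere. By invariance,
\[ X\ip{f_1}{Af_2}=\sum_x\vartheta_1(x)\vartheta_2(x+h)\,\EE\,w_X(\mathbf ux)w_X(\mathbf ux+\mathbf uh). \]
The same sum with $\gs[x\equiv a_2b_1\ (a_1a_2)]$ in place of $\vartheta_1(x)\vartheta_2(x+h)$ is $X(\mathcal M+o(1))$. If $x\in a_1a_2\mathcal C$ and every $|x|_v\ge\exp(2L^{9/10})$, the expectation is $(w_0(|\Nm x|/X)^2+o(1))/|\cU|$. It is always $O(1/|\cU|)$, and it vanishes unless $|\Nm x|\asymp X$ and every $|x|_v\ge1$.

The elements of norm $O(X)$ with every $|x|_v\gg1$ and some $|x|_v\ll\exp(2L^{9/10})$ lie in $O(L^{r-1/10})$ unit multiples of a cube of volume $O(X)$. By Selberg's sieve each of these contains $O(X/L^2)$ prime pairs, so they are negligible. The same sieve handles the elements of norm at most $\epsilon X$. We obtain \eqref{1.2} by letting $w_0$ approximate the indicator function of $(0,|\Nm(a_1a_2)|]$.
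\end{proof}

\begin{proof}[Deduction of the corollaries]
We have just seen that the $\alpha$ with a bounded conjugate are negligible. Among the others, primes of degree greater than one account for $O(X^{1/2}L^r)$ values. This gives Corollary \ref{C1}.

For Corollary \ref{C2}, the quadratic character of $K/K^+$ is given on principal ideals by $\psi(\alpha)\operatorname{sgn}\Nm\alpha$, where $\psi$ is a character modulo the finite conductor $\gf$. There is an $\alpha_0$ with $\psi(\alpha_0)=\psi(\alpha_0+2)\ne0$. This is clear if $\gf=(1)$. Otherwise it holds because $b(b+2)$ takes both nonzero square and nonsquare values in a field of odd order at least $5$. Apply Theorem \ref{T1} in $K^+$ to $g\alpha+\alpha_0$ and $g\alpha+\alpha_0+2$, where $g$ generates a power of $\gf$. For a suitable $\mathcal C$ both primes are inert in $K$.
\end{proof}

Fix a compact neighbourhood $\mathcal K$ of the support of $w$ in $K_\infty^\times$. Let $\cF$ be the class of functions $f$ on $\OO$ that are supported in $X^{1/n}\mathcal K$ and satisfy
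\[ |f|\le\vartheta_1+\vartheta_2+J_1+J_2+1 . \]
Everything proved below about $A$ holds for its adjoint $A^*$, with the indices $1$ and $2$ exchanged.

\begin{lemma}\label{L22}
For $f\in\cF$ and $u\in\cU$ we have, with a constant independent of $y$,
\begin{equation}\label{2.1} \ip{1+J_1+J_2}{|A_uf|^4}\ll1 . \end{equation}
Moreover, uniformly for $y'>y$,
\begin{equation}\label{2.2} \lim_{y\to\infty}\limsup_{X\to\infty}\ \ip{J_1}{|A((J_2'-J_2)w_X)|^2}=0 . \end{equation}
\end{lemma}

\begin{proof}
Let $\operatorname{ord}\gd$ be the order of the first basis unit modulo $\gd$. All $\gd$ of order at most $j$ divide one nonzero integer of norm $\exp(O(j^2))$. They therefore contribute $O((\log2j)^C)$ to $\sum\mu^2(\gd)C^{\omega(\gd)}/\Nm\gd$, and by partial summation
\begin{equation}\label{2.3} \sum_\gd\frac{\mu^2(\gd)C^{\omega(\gd)}}{\Nm\gd\operatorname{ord}\gd}<\infty\qquad\text{for every }C. \end{equation}
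Two independent random elements $u_1,u_2$ of $\Gamma(H)$ are congruent modulo $\gd$ with probability at most $1/\operatorname{ord}\gd+1/H$. If $u_1\ne u_2$, the primes of norm greater than $L$ contribute a bounded factor to $\prod_{\gp\mid u_1-u_2}(1+C/\Nm\gp)$. Hence this product has bounded mean over $u_1\neq u_2$.

Now expand the fourth power in \eqref{2.1}. For distinct units, Selberg's sieve bounds the normalized sum over $x$ by a product of six such factors, and we apply H\"older's inequality. Each coincidence among the units costs a factor $O(L)$ and has probability $H^{-r}$. This proves \eqref{2.1}.

In \eqref{2.2} expand the square and use the Chinese remainder theorem. For given units $u_1,u_2$ the mean over $x$ is at most a constant times
\[ \prod_{\substack{\gp\mid u_1-u_2\\ \Nm\gp\le y}}\Big(1+\frac C{\Nm\gp}\Big)\bigg(\prod_{\substack{\gp\mid u_1-u_2\\ y<\Nm\gp\le y'}}\Big(1+\frac2{\Nm\gp}\Big)-1\bigg)+o(1). \]
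In the limit its expectation is bounded by the part of \eqref{2.3} with $\Nm\gd>y$.
\end{proof}

\section{Exponential sums over the units}

For each class $b$ modulo $\gw$ that meets $\Gamma$, let $U^b(\theta)=\EE(e(h\mathbf u\theta)\mid\mathbf u\equiv b)$. Fix $\lambda$ with $(3/5)^r<\lambda<1$ and put
\[ \gB=\{\theta\in\TT:\ \max_b|U^b(\theta)|\ge\lambda\}. \]
This set is symmetric and is invariant under translation by $\gw^\perp$. The aim of this section is to show that it is small.

\begin{proposition}\label{P31}
There is a $\delta>0$ for which the following hold, with constants depending on $\gw$ and $\lambda$.
\begin{enumerate}
\item[(i)] The measure of $\gB$ is $O(X^{-3/5-\delta})$.
\item[(ii)] If $\Nm\gq\le X$, every coset of $\gq^\perp$ contains $O((\Nm\gq)^{1-\delta})$ points of $\gB$.
\end{enumerate}
\end{proposition}

We need two lemmas. Both apply equally to subgroups of finite index in $\Gamma$.

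\begin{lemma}\label{L32}
For $p\ge2$ and $\ell\ge1$ we have $\|U_\ell\|_{L^p(\TT)}\le(Cp/\ell)^{r/2}$.
\end{lemma}

\begin{proof}
Let $F$ be a trigonometric polynomial without constant term. Fix a place $v$, and let $F_s$ be the part of $F$ with frequencies $2^s\le|x_v|<2^{s+1}$. We claim that
\begin{equation}\label{3.1} \|F\|_{L^p}^2\ll p\sum_s\|F_s\|_{L^p}^2 . \end{equation}
Let $\theta$ be uniform on $\TT$. Let $\zeta_i\in K_v$ be independent random variables such that $2^i\zeta_i$ has a fixed smooth density of compact support. Then $F(\theta+\sum_{i>i_0}\zeta_i)$ has the same law as $F(\theta)$. Revealing $\theta,\zeta_{i_0+1},\zeta_{i_0+2},\dots$ in turn gives a martingale whose initial term tends to $0$ as $i_0\to-\infty$.

The contribution of $F_s$ to the $i$-th difference $d_i$ has norm $O(2^{-|i-s|}\|F_s\|_{L^p})$. For $i\ge s$ this is Bernstein's inequality. For $i<s$, averaging over $\zeta_{i+1}$ acts on $F_s$ as convolution with a kernel of total mass $O(2^{i-s})$ in absolute value. The martingale inequality $\|\sum d_i\|_{L^p}^2\ll p\sum\|d_i\|_{L^p}^2$ of \cite{Ri} now gives \eqref{3.1}. Apply \eqref{3.1} at $r$ places in succession. Each resulting piece of $U_\ell$ contains $O(1)$ units, and the lemma follows.
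\end{proof}

\begin{lemma}\label{L33}
Let $\epsilon>0$ and $N_0\ge1$. There are finitely many integers $N_j\ge N_0$ and sets $\gE_j\subset\TT$, each a union of at most $N_j^\epsilon$ open balls of radius $1/N_j$, with the following property. If the law of a random element $u$ of $\Gamma$ is sufficiently close in total variation to its translates by the basis units, then for all $\theta$,
\[ |\EE\,e(u\theta)|\le\max_j\PP(u\theta\in\gE_j)+\epsilon . \]
\end{lemma}

\begin{proof}
A proper subfield can have the same unit rank as $K$ only if $K$ is CM. Hence every subgroup of finite index in $\Gamma$ generates $K$, and it preserves no proper infinite closed subgroup of $\TT$. So the action of $\Gamma$ on $\TT$ is totally irreducible, and it is not virtually cyclic. For such an action, \cite[Theorem 1.2]{EL} states that an ergodic invariant probability measure is either Haar measure or has zero entropy under every element of $\Gamma$.

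Any invariant probability measure $\mu$ is thus a multiple of Haar measure plus a measure $\mu_0$ of zero entropy, and $|\int e\,d\mu|\le\mu_0(\TT)$. Take $u_0\in\Gamma$ with no conjugate of modulus $1$, and a finite partition of $\TT$ of small diameter. Its refinement under $u_0^j$, $|j|\le k$, has atoms of diameter $O(e^{-ck})$ and $\mu_0$-entropy $o(k)$. Hence $e^{o(k)}$ atoms carry all but $\epsilon/2$ of $\mu_0$. We obtain $N$ and $\gE$ of the required kind with
\[ \Big|\int e\,d\mu\Big|<\mu(\gE)+\epsilon . \]
This is an open condition on $\mu$. By compactness, finitely many such conditions cover a neighbourhood of the set of invariant measures. The law of $u\theta$ lies in that neighbourhood.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P31}]
Let $\Gamma'$ consist of the units in $\Gamma$ that are $1$ modulo $\gw$, and let $u_b\in\Gamma$ represent the class $b$. For $a\in\mathbb R^r$ choose $u(a)\in\Gamma'$, by means of a fundamental domain, so that
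\[ \log|u(a)|_j=n_jL/n-a_j+O(1)\qquad(1\le j\le r). \]
In this proof only, $a_j$ denotes a coordinate of $a$. Let $a$ be uniform in the simplex $\Delta=\{a_j\ge0,\ \sum a_j\le L\}$. The conditional law of $\mathbf u/u_b$ is within $o(1)$ of the law of $u(a)$.

To prove (i), fix $t>3/5$ with $t^r<\lambda$. Take $\epsilon$ small and then $N_0$ large. Multiplication by $hu_b$ preserves Haar measure. By Lemma \ref{L33} it is therefore enough, for one pair $(N,\gE)$, to bound the measure of the set of $\theta$ with $\PP(u(a)\theta\in\gE)\ge\lambda-2\epsilon$.

Write $a_j=a_j^0+i_jn_j\log N$ with $0\le a_j^0<n_j\log N$. Each integer $i_j$ takes at most $M=L/\log N+1$ values. For such a $\theta$, and for a proportion at least $\epsilon$ of the offsets $a^0$, the set
\[ P(\theta)=\{i:\ a\in\Delta,\ u(a)\theta\in\gE\} \]
has density at least $\lambda-4\epsilon$ among the $i$ with $a\in\Delta$. By Fubini's theorem we may fix the offset.

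Call $(i_1,\dots,i_j)$ \emph{heavy} if at least $\epsilon M^{r-j}$ elements of $P(\theta)$ begin with it. At most $r\epsilon M^r$ elements of $P(\theta)$ have an initial segment that is not heavy, so the other elements have density at least $t^r+\epsilon$. For each of these let $k_j$ be the number of $s<i_j$ such that $(i_1,\dots,i_{j-1},s)$ is heavy. The map $i\mapsto k$ is injective, since $i_1,i_2,\dots$ can be recovered in turn. The vectors $k$ with $\sum k_jn_j\log N<tL$ have density $t^r+o(1)$. Hence some $i$ satisfies
\begin{equation}\label{3.2} \sum_jk_jn_j\log N\ge tL . \end{equation}
There are at most $M^r2^{rM}$ choices for this $i$ and for the set of pairs $(j,s)$ counted by the $k_j$. Fix a choice, and order the pairs lexicographically. We bound the probability that all the corresponding segments are heavy.

For each pair let $\zeta_{j,s}$ be an independent random variable, uniform in a ball about $0$ in $K_j$. Choose the radius so that multiplication by $u(a)$ makes it a small constant when the $j$-th index of $a$ is $s$. We may replace $\theta$ by $\theta+\sum\zeta_{j,s}$. Every $a$ belonging to a pair later than $(j,s)$ has $j$-th index greater than $s$. So for a given pair, all the earlier variables together move $u(a)\theta$ by $O(1/N)$, and we can discard them after enlarging the balls of $\gE$ by a constant factor.

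Condition on $\theta$ and on the later variables. For each $a$ belonging to $(j,s)$, the probability over $\zeta_{j,s}$ of landing in the enlarged set is $O(N^{\epsilon-n_j})$. By Markov's inequality the segment is then heavy with probability $O(N^{\epsilon-n_j}/\epsilon)$. Multiplying these bounds and using \eqref{3.2}, we obtain the total measure
\[ \ll M^r(CN^\epsilon/\epsilon)^{rM}X^{-t}\ll X^{-t+2r\epsilon}. \]
This proves (i).

For (ii) we may assume that $\Nm\gq$ is large. Let $\ell=\lfloor c\log\Nm\gq\rfloor$ and $m=\lfloor c\ell\rfloor$, and form $U_\ell$ with the group $\Gamma'$. If $|U^b(\theta)|\ge\lambda$, approximate invariance and H\"older's inequality give
\[ \EE\big(|U_\ell(h\mathbf u\theta)|^{2m}\mid\mathbf u\equiv b\big)\ge(\lambda/2)^{2m}. \]
A nonzero signed sum of $2m$ elements of $h\Gamma'(\ell)$ has norm less than $\Nm\gq$, so it is not in $\gq$. The mean of the left side over any coset of $\gq^\perp$ is therefore $\|U_\ell\|_{L^{2m}}^{2m}$. By Lemma \ref{L32}, the proportion of such $\theta$ in the coset is at most $(2/\lambda)^{2m}(Cm/\ell)^{rm}\le e^{-m}$.
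\end{proof}

\section{Exponential sums over the primes}

Let $\Pi$ be the Fourier multiplier given by the indicator function of $\gB$. In this section we prove the following result.

\begin{proposition}\label{P41}
For fixed $\gw$ and $\lambda$, and $i=1,2$,
\[ \lim_{y'\to\infty}\limsup_{X\to\infty}\|\Pi((\vartheta_i-J_i')w_X)\|_2=0. \]
\end{proposition}

Put $S(\theta)=\sum_x\vartheta(x)w_X(x)e(\theta x)$. The transform of $\vartheta_iw_X$ is a fixed linear combination of sums $S(a_{3-i}(\theta+\gamma))$, with $\gamma\in(a_1a_2)^\perp$ and with $w$ dilated. These substitutions preserve Proposition \ref{P31}, at least for $\Nm\gq\le X^{1/2}$. It therefore suffices to treat $S$, and $\vartheta-J'$ in place of $\vartheta_i-J_i'$.

Consider the representations $\theta=\gamma+\beta$ in which $\gamma\in\TT$ has annihilator $\gq\neq0$ and $\beta\in K_\infty$. Let $Y(\theta)$ be the least value of
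\[ \Nm\gq\prod_v\max(1,|X^{1/n}\beta|_v). \]
Throughout this section $\epsilon$ is small and $\epsilon'$ is much smaller.

\begin{lemma}\label{L42}
If $Y(\theta)\ge X^{2/5-\epsilon}$, then $S(\theta)\ll X^{4/5+\epsilon}$.
\end{lemma}

\begin{proof}
Fix two fractional ideals. Let $\mathcal N(M)$ count the pairs $(m,k)$ in their direct product with
\[ 0<\|m\|\le CM^{1/n},\qquad\|\theta m-k\|\le X^{\epsilon'}(M/X)^{1/n}. \]
We claim that
\begin{equation}\label{4.1} \mathcal N(M)\ll X^{O(\epsilon')}\big(M^2/X+M/Y(\theta)\big). \end{equation}
Suppose that two of the pairs are independent over $K$. On multiplying by an integral basis, we find $2n$ independent lattice points in a bounded dilate of the convex body. The count is then bounded by the volume. Otherwise $\gamma=k/m$ is the same for all pairs. Then $m$ lies in a fractional ideal of norm $\gg\Nm\gq$, and
\[ |m_v|\ll X^{\epsilon'}M^{1/n}/\max(1,X^{1/n}|\beta_v|). \]
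A box about $0$ of volume $V$ contains $O(V/\Nm\gq)$ nonzero elements of such an ideal, as one sees on balancing its sides by a unit. This proves \eqref{4.1}.

Apply Vaughan's identity \cite[Chapter 13]{IK} to the ideal $(x)$, with both parameters $X^{2/5}$. Prime powers are negligible. After splitting into ideal classes we have $x=mm'$, where $m$ and $m'$ lie in fixed fractional ideals and $m$ is normalized to have conjugates of comparable size. In a Type I sum $m$ has norm about $M\le X^{4/5}$, and Poisson summation over $m'$ gives
\[ \ll X^{O(\epsilon')}\big(1+(X/M)\mathcal N(M)\big)\ll X^{O(\epsilon')}\big(X^{4/5}+X/Y(\theta)\big). \]
In a Type II sum let the smaller norm be about $M$, so that $X^{2/5}\ll M\ll X^{1/2}$. Separate the variables in $w_X$ by Mellin inversion on $K_\infty^\times$. Then apply Cauchy's inequality and Poisson summation in the longer variable. The square of the sum is
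\[ \ll X^{2+O(\epsilon')}(1+\mathcal N(M))/M\ll X^{8/5+\epsilon+O(\epsilon')}.\qedhere \]
\end{proof}

For the other frequencies we use unitary Hecke characters $\chi$. Their infinite components have the form $|x|^{it_v}(x/|x|)^{k_v}$. Let $\mathcal X$ be the set of primitive $\chi$ with conductor of norm at most $Q$ and $|t_v|+|k_v|\le T_v$, where $T_v\ge2$. Put $T=\prod T_v^{n_v}$. We give $\mathcal X$ Lebesgue measure along the lines $\chi\Nm^{it}$, so that its total measure is $O(Q^2T)$. For a fixed smooth $w_0$ with compact support in $(0,\infty)$, let
\[ P(\chi)=\frac1X\sum_\gp\chi(\gp)\log\Nm\gp\ w_0(\Nm\gp/X). \]

\begin{lemma}\label{L43}
If $QT\le X^{2/5-\epsilon}$, then $\int_{\mathcal X}|P|^p\ll L^{O(1)}$ for some $p=p(\epsilon)<2$.
\end{lemma}

\begin{proof}
We use two standard estimates. The first is the hybrid large sieve
\begin{equation}\label{4.2}
\int_{\mathcal X}\Big|\sum_{\Nm\ga\asymp N}c(\ga)\chi(\ga)\Big|^2\ll L^{O(1)}(N+Q^2T)\sum|c(\ga)|^2 .
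\end{equation}
It holds for unequal $T_v$ by the usual argument. In each ideal class pass to elements, using an auxiliary prime of norm $L^{O(1)}$ that does not divide the conductor. Plancherel's theorem on $K_\infty^\times/\OO^\times$, used as in \cite{Ga1}, reduces the integral to sums over boxes with relative sides $1/T_v$. Balance each box by a unit and apply the large sieve of \cite{Hu}, whose constant is the volume plus $Q^2$.

The second estimate follows from the functional equation. Suppose that the norm of the modulus of a character, times its archimedean conductor, is at most $Q_1\le X$. Then a smooth dyadic sum of the character of length $N$ is $O(Q_1^{1/2}X^{\epsilon'})$, and it is negligible if $N\ge Q_1X^{\epsilon'}$. A polar term $O(N(1+|t|)^{-2})$ must be added when the character is induced by $\Nm^{it}$.

Let $F=X^{4/5-\epsilon}$. Prime powers are harmless if $p>8/5$. Apply Heath-Brown's identity of order three \cite[Chapter 13]{IK}, smooth dyadic partitions, and Mellin inversion, and enlarge each $T_v$ by $X^{\epsilon'}$. We are left with $L^{O(1)}$ products of at most six factors
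\[ D(\chi)=N^{-1}\sum_{\Nm\ga\asymp N}c(\ga)\chi(\ga), \]
whose lengths have product $\asymp X$. A factor longer than $F^{1/2}$ has smooth coefficients, so only its polar term matters, and that term is acceptable. We may thus assume that all lengths are at most $F^{1/2}$.

Consider a factor with $N\ge X^{\epsilon/10}$, and let $\mathcal S\subset\mathcal X$ be the set where $|D|\ge N^{\sigma-1}$. We claim that
\begin{equation}\label{4.3} |\mathcal S|\ll L^{O(1)}F^{5(1-\sigma)/2}\qquad(\sigma\le1). \end{equation}
This is trivial for $\sigma\le1/2$. Choose a bounded integer $k$ with $F^{5/6}\le N^k\le F^{5/4}$. Applied to $D^k$, \eqref{4.2} gives
\[ |\mathcal S|\ll L^{O(1)}\big(N^{k(2-2\sigma)}+FN^{k(1-2\sigma)}\big), \]
which proves \eqref{4.3} for $1/2\le\sigma\le4/5$. Duality and the second estimate, applied to $\chi\overline{\chi'}$, give
\[ |\mathcal S|^2N^{k(2\sigma-2)}\ll L^{O(1)}\big(|\mathcal S|+|\mathcal S|^2F^{1/2}X^{-\epsilon/8}N^{-k}\big). \]
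For $\sigma\ge4/5$ we have $N^{k(2\sigma-1)}\ge F^{1/2}$, so the last term is absorbed and \eqref{4.3} follows.

Where the largest of the exponents $\sigma$ of these factors is given to within $1/L$, the whole product is $\ll L^{O(1)}X^{-(1-3\epsilon/5)(1-\sigma)}$. The lemma follows with $p=(2-5\epsilon/2)/(1-3\epsilon/5)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P41}]
Take $\epsilon\le\delta/4$. By Lemma \ref{L42} and Proposition \ref{P31}(i), the $\theta\in\gB$ with $Y(\theta)\ge X^{2/5-\epsilon}$ contribute $o(X)$ to $\int|S|^2$. The other $\theta$ lie in $L^{O(1)}$ families
\[ \theta=\gamma+\beta,\qquad\Nm\gq\le Q,\qquad|\beta_v|\le T_vX^{-1/n},\qquad QT\ll X^{2/5-\epsilon}. \]
Fix one family. For a primitive character $\psi$ of $(\OO/\gf)^\times$, put
\[ S_\psi(\beta)=\sum_x\vartheta(x)\psi(x)w_X(x)e(\beta x),\qquad m(\psi)=\frac1X\int|S_\psi(\beta)|^2d\beta, \]
where the integral is over the box just described. Enlarge each $T_v$ by $X^{\epsilon'}$ in the definition of $\mathcal X$, and take $w_0=1$ on the norms of the support of $w$. Then
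\begin{equation}\label{4.4} m(\psi)\ll\int_{\chi\in\mathcal X\text{ with finite part }\psi}|P(\chi)|^2+X^{-10}. \end{equation}
To see this, use duality to reduce to $\sum\vartheta\psi\Phi$, where $\Phi(x)=w_X(x)\int g(\beta)e(\beta x)d\beta$ and $\int|g|^2=1$. Sum $\psi\Phi$ over the units and expand the result in characters of $((\OO/\gf)^\times\times K_\infty^\times)/\OO^\times$. These are the restrictions of Hecke characters to principal ideals. By Plancherel's theorem the coefficients have square integral $O(1/X)$, and integration by parts makes them negligible outside $\mathcal X$. Cauchy's inequality gives \eqref{4.4}.

For $\gamma$ with annihilator $\gq$ we have
\[ S(\gamma+\beta)=\frac1{\phi(\gq)}\sum_{\gf\mid\gq}\ \sum_{\psi\text{ primitive mod }\gf}g(\psi,\gamma)S_\psi(\beta). \]
The Gauss sums $g(\psi,\gamma)$ are orthogonal as functions of $\gamma$ and are at most $(\Nm\gf)^{1/2}$ in modulus. Call $\psi$ exceptional if it is the finite part of some $\chi\in\mathcal X$ with $|P(\chi)|\ge L^{-B}$. By orthogonality and Lemma \ref{L43}, the other $\psi$ contribute $O(XL^{O(1)-B(2-p)})$ to the mean square. We fix $B$ so large that this is negligible.

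The function $|P(\chi\Nm^{it})|$ has bounded Lipschitz constant in $t$. So Lemma \ref{L43}, for a slightly larger family, shows that there are $L^{O(B)}$ exceptional characters. By Cauchy's inequality and Proposition \ref{P31}(ii), their contribution on $\gB$ from $\Nm\gq>L^{B'}$ is
\[ \ll XL^{O(B)}\max_\gf\sum_{\substack{\gf\mid\gq\\L^{B'}<\Nm\gq\le Q}}\frac{(\Nm\gq)^{1-\delta}\Nm\gf}{\phi(\gq)^2}\ll XL^{O(B)-\delta B'}. \]
This is negligible for large $B'$.

It remains to treat $\Nm\gq\le L^{B'}$. Coleman \cite{Co} proved that $L(s,\chi)$ has no zero with
\[ \operatorname{Re}s\ge1-c/\max\big(\log\Nm\gf,\ (\log V)^{2/3}(\log\log V)^{1/3}\big), \]
apart from a possible real zero of a real character. Here $V\ge16$ bounds $|\operatorname{Im}s|$ and the archimedean parameters. With Siegel's bound (see \cite{Mi}) and the explicit formula, this shows that $P(\chi)$ differs from its polar term by less than any power of $1/L$. By Lemma \ref{L43} and \eqref{4.4}, $m(\psi)$ is then smaller than any power of $1/L$ when $\gf\neq(1)$. The same holds for $\gf=(1)$ if $\vartheta$ is replaced by $\vartheta-1$, because the polar terms cancel.

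Let $S_0(\beta)=\sum w_X(x)e(\beta x)$. Up to an error $o(X)$ in mean square on $\gB$, we have shown that $S$ equals $\mu(\gq)S_0(\beta)/\phi(\gq)$ on the disjoint arcs $\Nm\gq\le L^{B'}$, $\|\beta\|\le LX^{-1/n}$, and is zero elsewhere. The transform of $J'w_X$ consists of those terms in which all prime factors of $\gq$ have norm at most $y'$. By Proposition \ref{P31}(ii), the remaining terms contribute $\ll X\sum_{\Nm\gq>y'}(\Nm\gq)^{1-\delta}\phi(\gq)^{-2}$. This completes the proof.
\end{proof}

\section{The small values of the unit sum}

Let $\chi_0$ be smooth and increasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For a small fixed $\eta>0$ put
\[ A^\sharp=\EE_{u\in\cU}\big(U_H\chi_0(|U_H|/\eta)\big)[u],\qquad A^\flat=A-A^\sharp . \]
We show here that $A^\flat$ can be neglected. No constant in this section depends on $y$ or $\eta$.

\begin{proposition}\label{P51}
For $f,f'\in\cF$ and $i=1,2$,
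\[ |\ip{f'}{A^\flat f}|+\ip{J_i}{|A^\flat f|^2}^{1/2}\ll\eta^{1/3}. \]
\end{proposition}

We begin with a way of passing from sums over $\OO$ to finite matrices. Let $\varphi:\mathbb Z^D\to\OO$ be a homomorphism, and let $t,t'$ be supported in a box $\cB\subset\mathbb Z^D$ centred at $0$. Write $(t*g)(x)=\sum_st(s)g(x+\varphi(s))$. Let $\bR$ be the matrix with entries $t(s'-s)$, for $s\in\cB$ and $s'\in\cB+\cB$, and define $\bR'$ from $t'$ in the same way. For a real function $\xi$ on $\OO$ put
\[ \bM_x=\bR'^*\operatorname{diag}\big(\xi(x+\varphi(s))\big)_{s\in\cB}\,\bR . \]
We write $\|\bM\|_{S_k}^k=\operatorname{tr}(\bM^*\bM)^{k/2}$ for even $k$. Let $\Omega=\{\|x\|\le CX^{1/n}\}$, with $C$ so large that $\Omega$ contains every $x$ for which $x+\varphi(\cB+\cB)$ meets the support of $g$ or $g'$.

\begin{lemma}\label{L52}
For even $k$ and $p=2k/(k-1)$,
\[ |\ip{\xi\,(t*g)}{t'*g'}|\le2^D\Big(\frac1X\sum_{x\in\Omega}\|\bM_x\|_{S_k}^k\Big)^{1/k}\|g\|_p\|g'\|_p . \]
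\end{lemma}

\begin{proof}
Replace $x$ by $x+\varphi(s)$ and average over $s\in\cB$. The summand becomes $|\cB|^{-1}$ times the form $\bM_x$, evaluated at the vectors $g(x+\varphi(s'))$ and $g'(x+\varphi(s'))$ indexed by $s'\in\cB+\cB$. Bound the operator norm by the $S_k$ norm, and apply H\"older's inequality in $x$, using $|\cB+\cB|\le2^D|\cB|$.
\end{proof}

For $T\ge0$ on $\TT$ let $\delta_\gp(T)=\sup_\theta\EE_{\gamma\in\gp^\perp}T(\theta+\gamma)$.

\begin{lemma}\label{L53}
Let $0<\tau\le1/2$, and let $m,\ell$ be integers with $1\le m\le c\tau^{1/2}\ell$. There is a trigonometric polynomial $0\le T\le1$, with frequencies of size at most $e^{C\ell}$, such that $T\ge1-e^{-m}$ wherever $|U_\ell|\ge\tau$. If $z\ge\tau^{-Cm}$, then $\delta_\gp(T)\le2e^{-m}$ for all but $O(\ell z^{1/4})$ primes $\gp$.
\end{lemma}

\begin{proof}
Let $P=1-(1-|U_\ell|^2)^{\lceil\tau^{-2}\rceil}$ and $T=1-(1-P^m)^{4^m}$. We have $P\ge1/2$ where $|U_\ell|\ge\tau$, which gives the lower bound. Also $T\le(8\tau^{-2})^m|U_\ell|^{2m}$. By Lemma \ref{L32},
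\[ \delta_\gp(T)\le(8\tau^{-2})^m\big((Cm/\ell)^{rm}+\pi_\gp\big), \]
where $\pi_\gp$ is the probability that $u_1+\dots+u_m-u_{m+1}-\dots-u_{2m}$ is a nonzero element of $\gp$, for random $u_j\in\Gamma(\ell)$. Since $r\ge4$, the first term contributes at most $e^{-m}$. A nonzero sum has $O(\ell)$ prime factors, so $\sum\pi_\gp\ll\ell$. We exclude the primes with $\pi_\gp>z^{-1/4}$.
\end{proof}

The next lemma handles one block of primes. Expectations over $x$ refer to Haar measure on the profinite completion of $\OO$.

\begin{lemma}\label{L54}
Let $0\le T\le1$ and $z\ge e^m$. Let $\mathcal P$ be a set of primes $\gp\nmid h$ with $z<\Nm\gp\le z^2$ and $\delta_\gp(T)\le2e^{-m}$, and let $\omega(x)$ count those dividing $x$. Let $\beta=\binom{\omega-1}d$ with $d\ge2$ even, or let $\beta=[\omega=0]$ and $d=0$. Put $\xi=b(\beta-\EE\beta)$, where $b$ is real and has period coprime to $\mathcal P$.

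Let $\Psi,\Psi'$ be trigonometric polynomials with frequencies of size $e^{O(\ell)}$ and $|\Psi|,|\Psi'|\le T$. Represent $\Psi[u]$ and $\Psi'[u']$ on the two factors of $\OO^2$, with $\varphi(s,s')=h(us+u's')$. Then for even $k$,
\[ \big(\EE\|\bM_x\|_{S_k}^k\big)^{1/k}\ll k^2e^{O(\ell/k)-m/2}\big(Ck(d+1)\big)^{d+1}\big(\EE|b|^k\big)^{1/k}. \]
\end{lemma}

\begin{proof}
Condition on $x$ modulo the period of $b$, and reveal its residues modulo the primes of $\mathcal P$ one at a time. The martingale differences of $\beta$ are $([\gp\mid x]-1/\Nm\gp)\Delta_\gp(x)$, with $|\Delta_\gp|\le(\omega+Cd+1)^d$. Those of $\bM_x$ are therefore
\[ \mathbf d_\gp=\bR'^*\operatorname{diag}(b\Delta_\gp)\,(\mathbf P_\gp-1/\Nm\gp)\,\bR, \]
where $\mathbf P_\gp$ projects on the points of $\cB$ with $\gp\mid x+\varphi(s,s')$. In each row and each column these points lie in one residue class modulo $\gp$. By Plancherel's theorem, $\bR$ and $\bR'$ are contractions, and the operator norms of $\mathbf P_\gp\bR$ and $\mathbf P_\gp\bR'$ are at most $\delta_\gp(T)^{1/2}$. Since $\sum_{\mathcal P}(\Nm\gp)^{-2}\ll e^{-m}$, we obtain
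\[ \sum_\gp\mathbf d_\gp^*\mathbf d_\gp\le Ce^{-m}\bR^*\operatorname{diag}\big(b^2(\omega+Cd+1)^{2d+1}\big)\bR . \]
The same bound, with $\bR'$, holds for $\sum\mathbf d_\gp\mathbf d_\gp^*$.

The noncommutative Burkholder--Gundy inequality \cite{PX,JX} bounds the norm $(\EE\|\cdot\|_{S_k}^k)^{1/k}$ of $\sum\mathbf d_\gp$ by $O(k^2)$ times the larger of the same norms of $(\sum\mathbf d_\gp^*\mathbf d_\gp)^{1/2}$ and $(\sum\mathbf d_\gp\mathbf d_\gp^*)^{1/2}$. The lemma follows, because $|\cB|=e^{O(\ell)}$ and $(\EE\omega^q)^{1/q}\ll q$.
\end{proof}

We now treat the small primes. For each large $z\in\cZ$ apply Lemma \ref{L53} with
\begin{equation}\label{5.1} \tau=(\log z)^{-10},\qquad\ell=\lfloor(\log z)^6\rfloor,\qquad m=\lfloor(\log z)^{1/2}\rfloor . \end{equation}
Call a prime with $z<\Nm\gp\le z^2$ \emph{good} if $\gp\nmid ha_1a_2$ and $\delta_\gp(T)\le2e^{-m}$. The sum of $1/\Nm\gp$ over all primes that are not good converges. Put
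\[ I_z(x)=\prod_{\gp\text{ good},\ \Nm\gp\le z}[\gp\nmid x]\Big(1-\frac1{\Nm\gp}\Big)^{-1}, \]
so that $I_z\ll\log z$ and $J_i\ll I_y$. Let $c_0$ be a small absolute constant, and let $Z$ be the largest element of $\cZ$ below $\exp(L^{c_0})$.

We say that $G$ has \emph{level} $\eta$ if $G=\psi(U_H)[u]f$ with $f\in\cF$ and $u\in\cU$, where $\psi$ is a function on the unit disc that is $O(1)$, has Lipschitz constant $O(1/\eta)$, and vanishes for $|\zeta|\le\eta$. In the next lemma $\eta$ may depend on $X$.

\begin{lemma}\label{L55}
Let $G,G'$ have level $\eta$. Let $y_1\le y_2\le Z$ be large elements of $\cZ$ with $(\log y_1)^{10}\ge4/\eta$. Let $b$ be real, with a fixed period whose prime factors have norm at most $y_1$. Then
\[ \ip{b(I_{y_2}-I_{y_1})G}{G'}\ll\sup|b|/\log y_1 . \]
\end{lemma}

\begin{proof}
It suffices to take $y_1=z$, $y_2=z^2$ and $|b|\le1$. Use the parameters \eqref{5.1}, and put $V(\theta)=\EE_{u'\in\Gamma(H)}T(u'\theta)$. Since
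\[ U_H(\theta)=\EE_{u'\in\Gamma(H)}U_\ell(u'\theta)+O(\ell/H), \]
we have $V\ge\tau$ wherever $|U_H|\ge4\tau$. Hence
\[ G=V[u]\,\frac{\psi(U_H)}{U_H\max(V,\tau)}[u]\,A_uf . \]
The middle factor is a function of $U_H$ and $V$ with Lipschitz constant $\tau^{-O(1)}$. Approximate it to within $\tau^3$ by a Bernstein polynomial of degree $\tau^{-O(1)}$. By \eqref{2.1} we obtain $g$ with
\[ \|G-V[u]g\|_2\ll\tau^3,\qquad\|g\|_2\le\tau^{-O(1)},\qquad\|g\|_4\le\exp(\tau^{-O(1)}). \]
Treat $G'$ in the same way. Since $\|G\|_2,\|G'\|_2\ll1/\tau$, the errors are acceptable. Take an even $k\asymp\tau^{-C}$. By interpolation $\|g\|_p\le\tau^{-O(1)}$ for $p=2k/(k-1)$.

Expand both averages $V$ and apply Lemma \ref{L52} with $\xi=b(I_{z^2}-I_z)$. The quantity $\|\bM_x\|_{S_k}^k$ is a combination, with coefficients of total size $e^{O(k\ell)}$, of conditions that at most $k$ translates of $x$ avoid certain primes of norm at most $Z$. For small $c_0$ we have $k\ell\le L^{1/5}$. Apply the Bonferroni inequalities of order $2\lfloor\sqrt L\rfloor$ in each class modulo the period of $b$. The moduli have norm $X^{o(1)}$, and the mean of each condition over $\Omega$ equals its expectation up to $O(e^{-\sqrt L})$. So Lemma \ref{L54} with $d=0$ applies, and gives the bound $\tau^{-O(1)}e^{-m/2}\ll1/\log z$.
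\end{proof}

On taking $\log y_1\asymp\eta^{-1/10}$ and using $I_z\ll\log z$ for $z\le y_1$, we find that
\begin{equation}\label{5.2} \ip{I_z}{|G|^2}\ll\eta^{-1/10}\|G\|_2^2+1 \end{equation}
for all $G$ of level $\eta$ and all $z\in\cZ$ with $z\le Z$. We next bring in the large primes.

\begin{lemma}\label{L56}
If $G$ has level $\tau$, with $L^{-11/10}\le\tau\le1/4$, then $\|G\|_2^2\ll\tau^{-2/3}$.
\end{lemma}

\begin{proof}
We may assume that $G=\psi(U_H)[u]f$ with $\psi(\zeta)=\chi_0(2|\zeta|/\tau)$, since this multiplier dominates the others up to a constant. Then $\mu=\ip fG\ge\|G\|_2^2$.

We construct a Brun--Hooley majorant (compare \cite{FH}). Let $z_0$ be the largest element of $\cZ$ below $\sqrt L$. Put $\log z_1=C_1\log L\log(1/\tau)$ and $z_{j+1}=z_j^2$, and let $j_0$ be the largest index with $\log z_{j_0}\le c_1\tau^{1/2}L$. For $1\le j\le j_0$ let
\[ m_j=\Big\lfloor c\min\Big(\tau^{1/2}H,\ \frac{\log z_j}{\log(1/\tau)}\Big)\Big\rfloor,\qquad d_j=2\min(j,j_0+1-j). \]
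Since $\tau^{1/2}H\gg L^{1/5}$, a large choice of $C_1$ makes $m_j$ exceed any prescribed multiple of $j^2\log L$.

Let $T_j$ be given by Lemma \ref{L53} with parameters $\tau/2$, $m_j$, $H$. Form $\beta_j$ as in Lemma \ref{L54}, with $d=d_j$, from the primes in $(z_j,z_j^2]$ that satisfy $\delta_\gp(T_j)\le2e^{-m_j}$. The omitted primes have bounded reciprocal sum. We have $\beta_j\ge0$, and $\EE\beta_j$ exceeds the density of the sifted set by $O(1/d_j!)$. Put $B_j=I_{z_0}\prod_{i\le j}\beta_i/\EE\beta_i$. By Mertens' theorem, on the support of $f$,
\begin{equation}\label{5.3} \vartheta_1+\vartheta_2\ll\frac L{2^{j_0}\log L}B_{j_0}\ll\tau^{-1/2}\log(1/\tau)B_{j_0}. \end{equation}
Also $B_j\le L^{O(j^2)}$ on $\Omega\setminus\{0\}$, and $(\EE B_j^k)^{1/k}\le L^{O(j^2)}$ for $k\le L$.

Approximate $\psi$ to within $e^{-m_j}$ by a polynomial $p_j$ with $|p_j|\le1$ and degree $(e^{m_j}/\tau)^{O(1)}$. Put $G_j=(T_jp_j(U_H))[u]f$. This function is supported in $\Omega\setminus\{0\}$, and $\|G-G_j\|_2\ll Le^{-m_j}$. Apply Lemma \ref{L52} with $\xi=B_j-B_{j-1}$, $g=g'=f$ and $k=2\lceil CH/m_j\rceil$. Now $\|\bM_x\|_{S_k}^k$ is a linear combination of periodic functions. The logarithm of the norm of each period is
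\[ \ll\sqrt L+k(j_0+1-j)\log z_j\ll c_1L+H(\log L)^2, \]
which is less than $L/2$ if $c_1$ is small.

Since $\|\bM_x\|_{S_k}^k\ge0$, we may majorize the indicator function of $\Omega$ by a nonnegative Schwartz function whose Fourier transform is supported in $\|\theta\|\ll X^{-1/n}$. Poisson summation then evaluates the sum over $x$ exactly, as a constant times $X\EE\|\bM_x\|_{S_k}^k$. Lemma \ref{L54} gives
\[ \ip{B_j-B_{j-1}}{|G_j|^2}\ll L^{O(j^2)}e^{-m_j/4}. \]
Summing over $j$, and exchanging $G_j$ for $G_{j-1}$ at each step, we obtain
\[ \ip{B_{j_0}}{|G_{j_0}|^2}=\ip{I_{z_0}}{|G|^2}+O(1). \]
Finally bound $\mu$ by Cauchy's inequality, using \eqref{5.3} for $\vartheta_1+\vartheta_2$ and then \eqref{5.2} for every part of the majorant of $f$. This gives
\[ \mu^2\ll\tau^{-1/2}\log(1/\tau)\,(\tau^{-1/10}\mu+1), \]
and so $\mu\ll\tau^{-2/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P51}]
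Fix $u$, and split the multiplier smoothly into dyadic ranges $|U_H|\asymp\tau\ll\eta$. Since $\|f\|_2^2,\|f'\|_2^2\ll L$, the range $|U_H|\ll L^{-11/10}$ contributes $o(1)$. Each other piece is $\tau$ times a function of level $\tau$. By Lemma \ref{L56}, applied to both $f$ and $f'$, it contributes $O(\tau^{1/3})$ to the first term. By \eqref{5.2} it contributes $O(\tau^{1-1/20-1/3})$ to the second. We sum over $\tau$ and average over $u$.
\end{proof}

\section{The correlations of the short divisor sum}

Fix a small $\epsilon_0>0$ and let $R=X^{1/8-\epsilon_0}$. For squarefree $\gd$ put
\[ \rho_\gd(x)=\prod_{\gp\mid\gd}\frac{1-[\gp\mid x]\Nm\gp}{\Nm\gp-1}. \]
Our short divisor sum and the associated Selberg weight are
\[ \Lambda_R=\sum_\gd\rho_\gd,\qquad\mathcal G=\sum_\gd\frac1{\phi(\gd)},\qquad\nu=\frac{\Lambda_R^2}{\mathcal G}. \]
Both sums run over the squarefree $\gd$ with $\Nm\gd\le R$ whose prime factors all have norm greater than $Z$. If $x$ has no prime factor with norm in $(Z,R]$, then
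\begin{equation}\label{6.1}
\nu(x)=\mathcal G\ge\prod_{\Nm\gp\le Z}\Big(1-\frac1{\Nm\gp}\Big)\sum_{\Nm\ga\le R}\frac1{\Nm\ga}
\sim\kappa\log R\prod_{\Nm\gp\le Z}\Big(1-\frac1{\Nm\gp}\Big).
\end{equation}
Let $b$ be a bounded real function with a fixed period, and put $\xi=bI_Z(\nu-1)$. Constants in this section may depend on $b$, $y$, $\eta$ and $\epsilon_0$.

\begin{proposition}\label{P61}
For $f\in\cF$ there is a function $\widetilde G$, independent of $b$, such that $\|A^\sharp f-\widetilde G\|_2\ll L^{-10}$ and
\[ \ip{\xi\widetilde G}{\widetilde G},\quad\ip{\xi\widetilde G}{w_X},\quad\ip{\xi w_X}{w_X}\quad\text{are all }o(1). \]
\end{proposition}

\begin{lemma}\label{L62}
For $h_1,\dots,h_4\in\OO$ of size $O(X^{1/n})$, the sum $X^{-1}\sum_{x\in\Omega}\prod_i\xi(x+h_i)$ is $O(L^C)$. If the $h_i$ are distinct, it is $O(L^C/Z)$.
\end{lemma}

\begin{proof}
We have $\rho_\gp^2=(1-(\Nm\gp-2)\rho_\gp)/(\Nm\gp-1)$. It follows that $\nu-1=\sum c(\gq)\rho_\gq$, where $1<\Nm\gq\le R^2$ and $|c(\gq)|\le3^{\omega(\gq)}$. The expectation of $\prod_i\rho_{\gq_i}(x+h_i)$ is a product of local factors. The factor at a prime $\gp$ dividing some $\gq_i$ is $O(1/\Nm\gp)$, even if absolute values are inserted. It is $O((\Nm\gp)^{-2})$ when the $h_i$ are distinct modulo $\gp$. Thus $\EE\prod_i(\nu(x+h_i)-1)\ll L^C$ in all cases. For distinct $h_i$ only $O(L)$ primes divide a difference, and the expectation is $O(L/Z)$.

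We treat the factors $bI_Z$ by the Bonferroni inequalities as in Lemma \ref{L55}, against the nonnegative products of values of $\nu$. These factors involve only primes of norm at most $Z$, so they are independent of $\nu$, and the truncation error is $O(L^Ce^{-\sqrt L})$. All moduli have norm at most $R^8X^{o(1)}\le X^{1-\epsilon_0}$. The number of points of $\Omega$ in each residue class is therefore the expected one, with relative error $O(X^{-\epsilon_0/n})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P61}]
Apply Lemma \ref{L33} with $\epsilon=c\eta$ and with $N_0$ large in terms of $\epsilon$. Convolve the indicator function of a $C/N_j$-neighbourhood of $\gE_j$ with a Fej\'er kernel. We get trigonometric polynomials $T_j$, with frequencies in $[-N_j,N_j]^n$ in an integral basis, such that
\[ 0\le T_j\le1,\qquad T_j\ge\tfrac12\text{ on }\gE_j,\qquad\int T_j\ll N_j^{\epsilon-n}. \]
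The absolute values of the coefficients of $T_j$ sum to at most $N_j^{2\epsilon}$. Put $V_j(\theta)=\EE_{u'\in\Gamma(H)}T_j(u'\theta)$. Then $\max_jV_j\ge\eta/4$ wherever $|U_H|\ge\eta$. So we can write
\[ U_H\chi_0(|U_H|/\eta)=\sum_j\psi_j(U_H,V_1,V_2,\dots), \]
where each $\psi_j$ is a fixed smooth function that vanishes for $V_j\le\eta/8$.

Let $W=L^{c_0/2}$, $m=m_j=\lfloor W/\log N_j\rfloor$ and $d=\lceil16m/\eta\rceil$. Approximate $\psi_j$ to within $L^{-20}$ by a polynomial of degree at most $W^{1/2}$, and multiply this polynomial by
\[ \sum_{i\ge m}\binom diV_j^i(1-V_j)^{d-i}. \]
The last factor lies in $[0,1]$ and is divisible by $V_j^m$. By Chernoff's bound it is at least $1-e^{-m/4}$ for $V_j\ge\eta/8$. Applying these polynomial multipliers to $f$, we obtain an approximation $\widetilde G$ of the required accuracy. It is an average over $u\in\cU$ of a bounded number of terms
\begin{equation}\label{6.2} V_j^m[u]g,\qquad\sup|g|\le\exp(O(\epsilon W/\eta)). \end{equation}
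The constants in exponents such as this one depend only on $K$. Since $U_H(0)=1$, some $V_j(0)$ is at least $1/4$. So $w_X$ also has the form \eqref{6.2}, with $g=V_j(0)^{-m}w_X$, up to a pointwise error $O(e^{-\sqrt L})$.

It remains to estimate $\ip{\xi V_j^m[u]g}{V_{j'}^{m'}[u']g'}$. Expand the powers as averages over independent units $u_i,u_i'\in\Gamma(H)$. Apply Lemma \ref{L52} with $k=4$ on $\OO^m\times\OO^{m'}$, where
\[ \varphi(s,s')=hu\sum_{i\le m}u_is_i+hu'\sum_{i\le m'}u_i's_i', \]
and $\cB=[-N_j,N_j]^{nm}\times[-N_{j'},N_{j'}]^{nm'}$. The matrix $\bR\bR^*$ connects only points with the same $s'$, and its entries are at most $(\int T_j)^m$. The corresponding statement holds for $\bR'\bR'^*$. Hence $\|\bM_x\|_{S_4}^4$ is a sum over rectangles in $\cB$, and the number of rectangles times the largest coefficient is $\exp(O(\epsilon W))$. Also $2^D=\exp(O(\epsilon W))$.

A rectangle contributes the product of $\xi$ at four points $x_1$, $x_1+k_1$, $x_1+k_2$, $x_1+k_1+k_2$. Here $k_1=hu\sum u_i(s_i-\tilde s_i)$, and $k_2$ is formed similarly from the other variables. For a random rectangle, at least half of the differences $s_i-\tilde s_i$ are nonzero, except with probability at most $2^mN_j^{-m/2}\ll e^{-W/3}$. If $q\ge m/2$ of them are nonzero, Fourier inversion, H\"older's inequality and Lemma \ref{L32} show that $k_1$ takes any given value with probability at most
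\[ \|U_H\|_{L^q}^q\le(Cm/H)^{rq/2}\le e^{-W}. \]
The same holds for $k_2$. The four points are therefore distinct except with probability $O(e^{-W/3})$. By Lemma \ref{L62} our expression is
\[ \ll\exp(O(\epsilon W/\eta))\big(L^C(e^{-W/3}+1/Z)\big)^{1/4}. \]
This is $o(1)$ if the constant in $\epsilon=c\eta$ is small.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Fix $\lambda$ with $(3/5)^r<\lambda<1$ and a small $\epsilon>0$, and take $\epsilon_0=\epsilon$. We use one more large parameter $\Theta$. In this section $o(1)$ denotes a quantity that tends to zero when we let $X\to\infty$, $y'\to\infty$, $y\to\infty$, $\eta\to0$ and $\Theta\to\infty$, in that order.

Put $g_i=f_i-J_iw_X$. By the prime number theorem for prime elements \cite{Mi}, $\ip{g_i}{bw_X}=o(1)$ for every bounded $b$ of period $\gw$. The mean of $J_1(x)J_2(x+hu)$ does not depend on $u\in\Gamma$, and it tends to $\gs/|\Nm(a_1a_2)|$ as $y\to\infty$. Hence
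\begin{equation}\label{7.1} \ip{f_1}{Af_2}=\mathcal M+\ip{g_1}{Ag_2}+o(1). \end{equation}

The units need not be equidistributed modulo $\gw$. To allow for this we introduce the periodic functions and seminorms
\[ D_1=AJ_2+\epsilon,\qquad D_2=A^*J_1+\epsilon,\qquad\|F\|_{(i)}^2=\ip{J_i/D_i}{|F|^2}. \]
We have $\ip{J_iD_iw_X}{w_X}=\mathcal M+O(\epsilon)+o(1)$.

\emph{Step 1.} There is a constant $c_*$, with $c_*^2=7\mathcal M+O(\epsilon)$, such that for $f\in(\Theta/\epsilon)\cF$,
\begin{equation}\label{7.2}
|\ip{g_1}{Af}|\le c_*\|Af\|_{(1)}+o(1),\qquad|\ip{g_2}{A^*f}|\le c_*\|A^*f\|_{(2)}+o(1).
\end{equation}
By symmetry it suffices to prove the first inequality. Let $\nu_1=(J_1/I_y)I_Z\nu$, where the quotient is $0$ when $J_1=0$. By \eqref{6.1}, and because the primes that are not good have a convergent reciprocal sum,
\[ f_1\le k_0\nu_1w_X,\qquad k_0=8+O(\epsilon). \]
Let $\widetilde G$ be given by Proposition \ref{P61}. That proposition removes the factor $\nu$ from $\nu_1$. Lemma \ref{L55} then replaces $I_Z$ by $I_y$, since $A^\sharp f$ is a multiple of an average of functions of level $\eta$, and so is $w_X$ up to an error $O(L^{-10})$ in $\|\cdot\|_2$. Using also Proposition \ref{P51}, we obtain
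\begin{align*}
\ip{g_1}{Af}&=\ip{f_1-\nu_1w_X}{\widetilde G}+o(1),\\
\ip{\nu_1/D_1}{|\widetilde G|^2}^{1/2}&=\|Af\|_{(1)}+o(1),\\
\ip{\nu_1D_1w_X}{w_X}&=\mathcal M+O(\epsilon)+o(1).
\end{align*}
Furthermore
\[ \frac1X\sum_{\nu_1(x)>0}\frac{D_1(f_1-\nu_1w_X)^2}{\nu_1}\le(k_0-2)\ip{D_1f_1}{w_X}+\ip{\nu_1D_1w_X}{w_X}, \]
and the right side is $7\mathcal M+O(\epsilon)+o(1)$. Cauchy's inequality gives \eqref{7.2}.

\emph{Step 2.} Let $\mathcal AF=A^*(J_1F/D_1)$. We claim that
\begin{equation}\label{7.3}
\|\mathcal AF\|_{(2)}\le\|F\|_{(1)},\qquad\text{and}\qquad\|\mathcal AF\|_{(2)}\le\lambda\|F\|_{(1)}\ \text{ if }\Pi F=0 .
\end{equation}
By duality we must bound $\ip{J_1F_1}{A(J_2F_2)}$, where $F_1=F/D_1$. Split $x$ into classes $a$ and $\mathbf u$ into classes $b$ modulo $\gw$, and let $p_b=\PP(\mathbf u\equiv b)$. Restriction to a class commutes with $\Pi$, because $\gB$ is invariant under $\gw^\perp$. If $\Pi F=0$, Plancherel's theorem therefore gives the bound
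\[ \lambda\sum_{a,b}p_bJ_1(a)J_2(a+hb)\,\big\|F_1[x\equiv a]\big\|_2\,\big\|F_2[x\equiv a+hb]\big\|_2 . \]
By Cauchy's inequality this is at most $\lambda\ip{J_1D_1}{|F_1|^2}^{1/2}\ip{J_2D_2}{|F_2|^2}^{1/2}$. For general $F$ the same argument works with $1$ in place of $\lambda$. This proves \eqref{7.3}. The commutation also shows that $\Pi$ and $1-\Pi$ are contractions for $\|\cdot\|_{(1)}$.

\emph{Step 3.} Let $F=Ag_2$. By Proposition \ref{P41} and \eqref{2.2},
\[ \|\Pi F\|_{(1)}\le\|A((J_2'-J_2)w_X)\|_{(1)}+o(1)=o(1). \]
Let $F'=F\,[|F|\le\Theta]$. By \eqref{2.1}, $\|F\|_{(1)}$ is bounded in terms of $\epsilon$, and $\|F-F'\|_{(1)}=o(1)$. The function $J_1F'/D_1$ lies in $(\Theta/\epsilon)\cF$, so \eqref{7.2} and \eqref{7.3} give
\[ \|F\|_{(1)}^2=\ip{\mathcal AF'}{g_2}+o(1)\le c_*\|\mathcal AF'\|_{(2)}+o(1)\le c_*\lambda\|F\|_{(1)}+o(1). \]
Thus $\|F\|_{(1)}\le c_*\lambda+o(1)$. A second use of \eqref{7.2} gives
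\[ |\ip{g_1}{Ag_2}|\le c_*^2\lambda+o(1)=\big(7\mathcal M+O(\epsilon)\big)\lambda+o(1). \]
We insert this in \eqref{7.1}, and let $\epsilon\to0$ and $\lambda\to(3/5)^r$. This proves Theorem \ref{T2}, and with it Theorem \ref{T1}. \qed

\end{document}
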